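\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ntr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{Superactivation of Quantum Channels\\ and a Reverse Data-Processing Theorem for Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which quantum channels can be superactivated. A channel adds nothing to the quantum capacity of any other channel if and only if some measurement of its input is completely less noisy than the channel itself. The same condition is necessary and sufficient for the private capacity. Every channel that violates it has positive quantum capacity when paired with a suitable channel of zero private capacity. The condition is strictly weaker than entanglement breaking: the qubit depolarizing channel satisfies it exactly up to the shrinking factor $(\sqrt{13}-1)/6$, and some entanglement-binding channels satisfy it too. This answers a question of Smith and Yard.
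\end{abstract}

A \emph{reverse data-processing theorem} starts from a family of inequalities between the performances of two channels and derives a structural relation between them. Buscemi~\cite{Bus} proves such theorems for guessing probabilities and min-entropies, where the resulting relation is degradability. For Shannon entropy this conclusion fails already for classical channels~\cite{KM}.

The figures of merit of greatest interest, however, are capacities. Let $Q$ and $P$ denote the quantum and the private capacity. Suppose that a channel $\mN$ is entanglement breaking, that is, obtained by post-processing a measurement. Data processing then gives~\cite{WY}
\begin{equation}\label{eq:inert}
Q(\mN\otimes\mM)=Q(\mM),\qquad P(\mN\otimes\mM)=P(\mM)\qquad\text{for every channel }\mM .
\end{equation}
In the terminology of~\cite{WY}, the \emph{potential capacities} of $\mN$ vanish. Zero capacity alone does not imply~\eqref{eq:inert}. Smith and Yard~\cite{SY} found two channels with $Q=0$ whose product has $Q>0$, and such \emph{superactivation} has recently been found for $P$ as well~\cite{ZW2,GHE}. Smith and Yard asked whether all entanglement-binding channels can be superactivated, or only those with positive private capacity.

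We address the general problem behind that question. Which channels can be superactivated? What can be concluded about $\mN$ from~\eqref{eq:inert}?

\section{Comparison of channels and measurements}

All quantum systems are finite dimensional. A channel $\mN:A\to B$ has adjoint $\mN^\dagger$ and complement $\mN^c:A\to E$. The capacities $Q\le P$ are the regularizations of~\cite{Dev,CWY}
\[
Q^{(1)}(\mN)=\max_{\rho_{RA}}\,[-H(R|B)],\qquad P^{(1)}(\mN)=\max_{\rho_{UA}}\,[H(U|E)-H(U|B)] .
\]
Here and below, $U$ is classical. A channel is \emph{antidegradable} if $\mN^c$ is degradable to $\mN$, which forces $P=0$. It is \emph{PPT} if its Choi operator has a positive partial transpose, which forces $Q=0$.

A \emph{measurement} of $A$ will be a positive Borel measure $\mu$ on the pure states $\psi=|\psi\rangle\langle\psi|$ with $\int\psi\,d\mu=I$. Every POVM can be refined to one of these. We call the outcome $Z$. For a state $\rho_{RAC}$ we put $\rho^\psi=\langle\psi|\rho|\psi\rangle$ and
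\begin{equation}\label{eq:HZ}
H(R|ZC)=\int \Tr[\rho^\psi]\;H(R|C)_{\rho^\psi/\Tr\rho^\psi}\;d\mu(\psi).
\end{equation}
The integrand is continuous in $\psi$.

\begin{definition}[Classical domination]\label{def:dom}
A channel $\mN:A\to B$ is \emph{classically dominated} if there is a measurement $\mu$ of $A$ such that, for every auxiliary system $C$ and every classical-quantum state $\rho_{UAC}$,
\begin{equation}\label{eq:dom}
H(U|ZC)\le H(U|BC).
\end{equation}
\end{definition}

Inequality~\eqref{eq:dom} is the K\"orner--Marton ordering with a quantum ancilla, known as the \emph{completely less noisy} ordering~\cite{HRF} (see also~\cite{Wat}). It involves a single use of $\mN$.

\section{Main result: equivalence relations}

\begin{theorem}\label{th:main}
For every quantum channel $\mN$, the following conditions are equivalent.
\begin{enumerate}[label=\roman*)]
\item $\mN$ is classically dominated.
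\item $Q(\mN\otimes\mM)=Q(\mM)$ for every channel $\mM$.
\item $P(\mN\otimes\mM)=P(\mM)$ for every channel $\mM$.
\item $Q(\mN\otimes\mM)=0$ whenever $Q(\mM)=0$.
\item $P(\mN\otimes\mM)=0$ whenever $P(\mM)=0$.
\item $Q(\mN\otimes\mM)=0$ whenever $P(\mM)=0$.
\end{enumerate}
\end{theorem}

Thus a channel either contributes nothing to either capacity in any context, or it transmits quantum information with a partner that cannot even transmit private bits. In particular, the two potential capacities vanish on the same set.

Earlier superactivation results concern particular classes of channels. For $Q$ these include PPT channels with $P>0$~\cite{SY}, and erasure and high-dimensional depolarizing channels~\cite{BOS}. For $P$ they are specific families paired with an erasure channel~\cite{ZW2,GHE,Hir}. In the opposite direction, Zhu and Wang~\cite{ZW1} found a channel that is not antidegradable although its complement is completely less noisy than it. That property excludes superactivation by antidegradable partners~\cite{Hir}, but not by general ones. To our knowledge, no characterization was known, and \eqref{eq:inert} was known only for entanglement-breaking channels.

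\begin{corollary}[Depolarizing channel]\label{cor:dep}
The qubit channel $\rho\mapsto\lambda\rho+(1-\lambda)I/2$, $0\le\lambda\le1$, satisfies the conditions of Theorem~\ref{th:main} if and only if
\[
\lambda\le\lambda_*=\frac{\sqrt{13}-1}{6}\approx0.434 .
\]
\end{corollary}

This channel is entanglement breaking exactly for $\lambda\le1/3$, and antidegradable for $\lambda\le2/3$. For $1/3<\lambda\le\lambda_*$ it therefore distributes entanglement that is distillable by two-way communication, yet it never raises $Q$ or $P$. For $\lambda_*<\lambda\le2/3$ both of its capacities vanish and can be superactivated.

\begin{corollary}[PPT channels]\label{cor:ppt}
Some PPT channels are classically dominated without being entanglement breaking. Some channels that are both PPT and antidegradable are not classically dominated.
\end{corollary}

Hence neither alternative in the question of Smith and Yard holds. (That the second one fails also follows by combining~\cite{ZW2} with~\cite{SY}.) For a channel that is both PPT and antidegradable, a superactivating partner can be neither PPT nor of the type found in~\cite{ZW1}, because both classes are closed under tensor products. The proof therefore needs a different way of showing that a capacity is zero, which is given in Proposition~\ref{prop:zero}.

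\section{Proof of Theorem~\ref{th:main}}

Since $Q\le P$, the implications (ii)$\Rightarrow$(iv)$\Rightarrow$(vi) and (iii)$\Rightarrow$(v)$\Rightarrow$(vi) are immediate. We first show that (i) implies (ii) and (iii). The rest of the section proves (vi)$\Rightarrow$(i).

\subsection{Dominated channels add no capacity}

Assume~\eqref{eq:dom}. Apply it to two states $\rho$ and $\sigma>0$ on $AC$ with probabilities $t$ and $1-t$, divide the resulting mutual informations by $t$, and let $t\to0$. The limit is uniform in $\psi$, because $\sigma^\psi$ is bounded below. With $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$ we obtain, as in~\cite{Wat,HRF},
\begin{equation}\label{eq:rel}
D(\rho_{BC}\|\sigma_{BC})\le\int D(\rho^\psi\|\sigma^\psi)\,d\mu .
\end{equation}
Replace $C$ by $RC$ and take $\sigma=\rho_R\otimes\rho_{AC}$. This gives $H(R|ZC)\le H(R|BC)$ for faithful states $\rho_{RAC}$, and by continuity for all states.

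If $C'$ purifies $RAC$, then $H(R|BC')=-H(R|EC)$. Also $H(R|ZC')=-H(R|ZC)$, since the state of $RCC'$ given $Z$ is pure. Therefore
\[
H(R|EC)\le H(R|ZC)\le H(R|BC).
\]
Let $B'$ and $E'$ be the output and environment of $\mM$. Then
\begin{align*}
-H(R|BB')&\le-H(R|ZB')\le Q^{(1)}(\mM),\\
H(U|EE')-H(U|BB')&\le H(U|ZE')-H(U|ZB')\le P^{(1)}(\mM),
\end{align*}
because the middle terms are averages over inputs to $\mM$ alone. As $\mM$ is arbitrary, the factors $\mN$ can be removed from $\mN^{\otimes n}\otimes\mM^{\otimes n}$ one at a time. This proves (ii) and (iii).

\subsection{A sampling lemma}

We shall need to pass from product inputs to arbitrary inputs at a small exponential cost. Lemma~\ref{lem:sample} does this in the spirit of the exponential de Finetti theorem~\cite{Ren}, but without any symmetry assumption. The idea of measuring and then conditioning to remove correlations is taken from~\cite{RT,BH}. We combine it with a change of measure to obtain a multiplicative bound. Logarithms in this subsection are natural.

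\begin{lemma}\label{lem:class}
Let $\mathcal C$ be a compact convex set of distributions on a finite alphabet, with all probabilities at least $\beta>0$. For every $\delta>0$, all sufficiently large $L$, and all $N$, the following holds.

Let $\nu$ be a law of $z=(z_{i,t})_{i\in[N],t\in[L]}$ under which the conditional law of each coordinate, given all the others, lies in $\mathcal C$. For $s\in[L]^N$ put $z_s=(z_{i,s_i})_i$. Let $g_s\ge0$ be functions with $\E_\pi g_s\le1$ for every product $\pi$ of $N$ elements of $\mathcal C$. Then, for uniform $s$,
\[
\Xi:=\E_s\E_\nu\,g_s(z_s)\le e^{\delta N}.
\]
\end{lemma}

\begin{proof}
Put $b=\ln(1/\beta)$. Then $g_s\le e^{bN}$, and the alphabet has at most $e^b$ letters. We may assume $\Xi\ge1$. From now on, $(s,z)$ has the law $\tilde\nu(s,z)=L^{-N}\nu(z)g_s(z_s)/\Xi$. With $D_1=N\ln L-H(s|z)$,
\begin{equation}\label{eq:tilt}
D(\tilde\nu_z\|\nu)+D_1=\E\ln g_s(z_s)-\ln\Xi\le bN .
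\end{equation}

Given $z$, draw $s^1,\dots,s^\ell$ independently from $\tilde\nu(s|z)$, and put $w^j=(s^j,z_{s^j})$. Each coordinate $e=(i,t)$ satisfies $\sum_jI(z_e;w^j|w^{<j})\le b$. Fix $j$ for which the average over $e$ of $I(z_e;w^j|w^{<j})$ is at most $b/\ell$. Write $\lambda=w^{<j}$, $s=s^j$, and $w=w^j=(w_1,\dots,w_N)$, where $w_i=(s_i,z_{i,s_i})$.

We have $I(z;w^1)\le D_1+bN\le2bN$. By conditional independence,
\[
\E D(\tilde\nu_{z|\lambda}\|\nu)=D(\tilde\nu_z\|\nu)+I(z;\lambda)\le2\ell bN .
\]
Order the coordinates. Let $p_e$ be the law of $z_e$ given $\lambda$, and let $\pi_e=\E[\nu(z_e=\cdot\,|z_{<e})\,|\,\lambda]$, which lies in $\mathcal C$. The chain rule and joint convexity give $\sum_e\E D(p_e\|\pi_e)\le2\ell bN$.

Let $p'_{i,t}$ be the law of $z_{i,t}$ given $(\lambda,w_{<i})$, so that $\E D(p'_e\|p_e)\le I(z_e;w|\lambda)$. Put $f_e=\|p'_e-\pi_e\|_1$. By Pinsker's inequality,
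\[
\frac1{NL}\sum_e\E f_e\le\eta:=\sqrt{2b/\ell}+\sqrt{4\ell b/L}.
\]

Given $\lambda$, the function $g$ has mean at most one when $s$ is uniform and the sampled letters have law $\bigotimes_i\pi_{i,s_i}$. The variational formula for relative entropy therefore gives
\[
\E\ln g_s(z_s)\le\sum_i\E\ln\frac{\Pr(w_i|\lambda,w_{<i})}{L^{-1}p'_{i,s_i}(z_{i,s_i})}+\sum_i\E\ln\frac{p'_{i,s_i}(z_{i,s_i})}{\pi_{i,s_i}(z_{i,s_i})}.
\]
By data processing under $(t,z)\mapsto(t,z_{i,t})$, the $i$-th term of the first sum is at most
\[
\ln L-H(s_i|z,\lambda,w_{<i})=\ln L-H(s_i|z,s_{<i}).
\]
So the first sum is at most $D_1$. The second is at most $\beta^{-1}\sum_i\E f_{i,s_i}$.

For $a>0$ and $0\le f\le2$ we have $e^{af}\le1+e^{2a}f$. A second use of the variational formula, conditionally on $(\lambda,w_{<i})$, gives
\[
a\sum_i\E f_{i,s_i}\le\sum_i[\ln L-H(s_i|\lambda,w_{<i})]+e^{2a}\eta N\le D_1+e^{2a}\eta N .
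\]
Together with~\eqref{eq:tilt}, these bounds yield $\ln\Xi\le N(b+e^{2a}\eta)/(a\beta)$. Choose $a$, then $\ell$, then $L$ large.
\end{proof}

On any system we can fix a finite POVM $\{F_z\}$ with $F_z>0$, and Hermitian operators $\Theta_z$, such that
\begin{equation}\label{eq:frame}
\sum_z\Tr[F_z\tau]\,\Theta_z=\tau\quad\text{for all }\tau .
\end{equation}
Indeed, take a slightly noisy informationally complete POVM and its dual frame.

\begin{lemma}[Sampling]\label{lem:sample}
For every system $X$ and every $\delta>0$, there are arbitrarily large $m$ such that the following holds for all $n$.

Let $\sigma$ be any state of $nm$ copies of $X$, indexed by $[n]\times[m]$. For $s\in[m]^n$, let $\sigma_s$ be its marginal on the systems $(i,s_i)$. Let $\Phi$ be a Hermiticity-preserving linear map with $\|\Phi(\tau_1\otimes\dots\otimes\tau_n)\|_1\le1$ for all states $\tau_i$. Then
\[
\E_s\|\Phi(\sigma_s)\|_1\le(1+\delta)^n .
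\]
\end{lemma}

\begin{proof}
Put $\Omega_s=\Phi^\dagger(\operatorname{sgn}\Phi(\sigma_s))$. Then $\|\Phi(\sigma_s)\|_1=\Tr\Omega_s\sigma_s$. Moreover $|\Tr\Omega_s\bigotimes_ix_i|\le\prod_i\|x_i\|_1$ for Hermitian $x_i$, by spectral decomposition.

Let $m=qL$, and split each of the $n$ blocks into $q$ groups of $L$ systems. Measure every system with $\{F_z\}$. The law $\nu$ of the outcomes satisfies the hypothesis of Lemma~\ref{lem:class}, with $N=nq$ and $\mathcal C=\{(\Tr F_z\tau)_z:\tau\text{ a state}\}$.

Let $t\in[L]^N$ select one system from each group $(i,j)$, and call its outcome $y_{i,j}$. A further choice $j\in[q]^n$ of one group per block determines an element $s(t,j)\in[m]^n$. Define
\[
h_t(y)=\E_j\Tr\Big[\Omega_{s(t,j)}\bigotimes_i\Theta_{y_{i,j_i}}\Big].
\]
By~\eqref{eq:frame}, $\E_s\|\Phi(\sigma_s)\|_1=\E_t\E_\nu h_t$.

Now let the $y_{i,j}$ be independent, with laws in $\mathcal C$, and expand $h_t^2$ as an average over $j$ and $j'$. Whenever $j_i\ne j'_i$, taking expectations replaces both $i$-th factors by states. With $\vartheta=\max_z\|\Theta_z\|_1$, this gives
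\[
\E h_t^2\le\E_{j,j'}\vartheta^{2\#\{i:\,j_i=j_i'\}}\le(1+\vartheta^2/q)^n .
\]
Lemma~\ref{lem:class}, applied to a multiple of $|h_t|$, now gives $\E_t\E_\nu|h_t|\le(1+\vartheta^2/q)^{n/2}e^{\delta'nq}$. Choose $q$ large, then $\delta'$ small, then $L$ large.
\end{proof}

\subsection{Undominated channels open locks}

\begin{definition}[Lock]
A \emph{$(d,\varepsilon)$-lock} is a quantum instrument $\{\Lambda_a\}_{a\in\{0,1\}^2}$ from a system $X$ to a system $G$, with $\dim G\le d$, such that the maps $\Phi_v=\sum_a(-1)^{v\cdot a}\Lambda_a$ satisfy
\[
\|\Phi_v(\tau)\|_1\le\varepsilon\quad\text{for all states $\tau$ of $X$ and all }v\in\{0,1\}^2\setminus\{0\}.
\]
The channel $\mN$ \emph{opens} the lock if, for some $j$ and some input state on $XA^j$, the key $a$ can be guessed from $GB^j$ with probability at least $0.95$.
\end{definition}

\begin{proposition}\label{prop:lock}
If $\mN$ is not classically dominated, there is $c>0$ such that $\mN$ opens $(d,d^{-c})$-locks with arbitrarily large $d$.
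\end{proposition}

\begin{proof}
\emph{Step 1: one state that works against all measurements.} For each $\mu$, some $\rho_{UAC}$ makes $H(U|ZC)-H(U|BC)$ positive. This difference is continuous and affine in $\mu$, and the measurements form a weakly compact convex set. It is also affine under mixtures of states whose label is included in $C$.

By compactness, finitely many states suffice. The minimax theorem then gives a single $\rho_{UAC}$ with $\min_\mu H(U|ZC)>H(U|BC)$. After one more small admixture we may assume $\rho_A>0$.

Let $f(\psi)$ be the integrand of~\eqref{eq:HZ} for this state. The function $x\mapsto\min\{\int f\,d\mu:\int\psi\,d\mu=x\}$ is finite, convex and homogeneous on the positive cone. A supporting hyperplane at the interior point $I$ gives a Hermitian $\Omega$ with
\[
f(\psi)\ge\langle\psi|\Omega|\psi\rangle\ \text{ for all }\psi,\qquad\Tr\Omega>H(U|BC).
\]
Let $\varphi_{\bar AA}$ purify $\rho_A$, with $\bar A\cong A$. Write $\rho=(\Lambda\otimes\id)(\varphi)$ for a channel $\Lambda:\bar A\to UC$. The map $x\mapsto\Tr_A[(I\otimes x)\varphi]$ is a linear bijection that takes the positive rank-one operators onto the positive rank-one operators. Hence there is a Hermitian $\Omega'$ on $\bar A$ with
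\[
H(U|C)_{\Lambda(\tau)}\ge\Tr\Omega'\tau,\qquad H(U|BC)<\Tr\Omega'\varphi_{\bar A}.
\]
The first inequality holds for pure $\tau$, and by concavity for all states.

\emph{Step 2: removing the dependence on $\tau$.} Take $r>\|\Omega'\|$ and $J=(rI-\Omega')/(2r)$. Modify $\Lambda$ as follows. With probability $1/(1+2r)$, act as before. Otherwise measure $\{J,I-J\}$, and let $U$ be a fair coin after the first outcome and a constant after the second. Record the alternative and the outcome in $C$. With $h=r/(1+2r)$, the new channel satisfies
\begin{equation}\label{eq:gap}
H(U|BC)_{(\Lambda\otimes\mN)(\varphi)}<h\le H(U|C)_{\Lambda(\tau)}\quad\text{for all states }\tau .
\end{equation}

\emph{Step 3: amplification.} Choose $h_1$ and $\delta>0$ with $H(U|BC)<h_1=h-2\delta$, and apply $\Lambda^{\otimes k}$ with $k$ large. By source coding with quantum side information~\cite{DW}, there is a function $e(U^k)$ of $\lceil kh_1\rceil$ bits such that, on input $\varphi^{\otimes k}$, the string $U^k$ can be recovered from $e(U^k)B^kC^k$ with probability at least $0.95$. Write $U^k$ in binary, let $T$ be a uniformly random binary matrix with two rows, and set
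\[
a=TU^k,\qquad G_0=(C^k,e(U^k),T).
\]

Consider any product input $\tau_1\otimes\dots\otimes\tau_k$. By~\cite[Thm.~7 and Lemma~8]{TCR}, additivity of R\'enyi entropies, and~\eqref{eq:gap}, the smooth min-entropy satisfies
\[
H_{\min}^\eta(U^k|C^k)\ge kh-4k(\alpha-1)\log^2\big(1+2\sqrt{|U|}\big)-\frac{\log(2/\eta^2)}{\alpha-1}
\]
for all $\alpha>1$ sufficiently close to one, depending only on $|U|$. Fix $\alpha$ so that the second term is at most $k\delta/2$ in absolute value, and take $\eta=2^{-(\alpha-1)\delta k/8}$. For large $k$ the right side is at least $k(h-\delta)$.

Revealing $e(U^k)$ lowers the smooth min-entropy by at most $\lceil kh_1\rceil$. The leftover hash lemma then shows that $a$ is $O(\eta+2^{-\delta k/2})$-close in trace norm to a uniform key independent of $G_0$ (see~\cite{Tom} for both facts). So there is $c_1>0$ such that, for large $k$, the maps $\Phi_v$ with $v\ne0$ send every product state to an operator of trace norm at most $2^{-2c_1k}$.

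\emph{Step 4: arbitrary inputs.} Take $m$ from Lemma~\ref{lem:sample}, for the system $\bar A$ and with $2^{c_1}$ in place of $1+\delta$. It does not depend on $k$. Let $X=\bar A^{km}$. The lock chooses $s\in[m]^k$ uniformly, applies the instrument of Step~3 to the selected systems, and outputs $G=(G_0,s)$.

By Lemma~\ref{lem:sample}, this is a $(2^{c_2k},2^{-c_1k})$-lock for some constant $c_2$. The channel $\mN$ opens it with the input $\varphi^{\otimes km}$. Take $c=c_1/c_2$.
\end{proof}

\subsection{The locked channel}

We now encrypt a qubit with the key of a lock. Using one input to scramble another is the idea behind retro-correctable channels~\cite{BDSS,SS}.

Let $\xi_v$, $v\in\{0,1\}^2$, be the Pauli matrices, with $\xi_0=I$. Let $\mathcal T_a$ be the Pauli conjugation with $\mathcal T_a(\xi_v)=(-1)^{v\cdot a}\xi_v$. Put $\gamma=1/50$.

The \emph{locked channel} $\mM$ takes as input $m$ copies $X_1,\dots,X_m$ of $X$ and a qubit $Y$. It picks $s\in[m]$ uniformly, reveals $s$ to the receiver, and discards all $X_t$ with $t\ne s$. It then does one of three things, without revealing which:
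\begin{enumerate}
\item With probability $1-2\gamma$, it applies the lock to $X_s$, applies $\mathcal T_a$ to $Y$, and outputs $GY$.
\item With probability $\gamma$, it does the same and then replaces $Y$ by the maximally mixed state.
\item With probability $\gamma$, it discards $X_sY$ and outputs the maximally mixed state of $GY$.
\end{enumerate}

\begin{proposition}\label{prop:zero}
For every $c>0$ there is $d_0$ such that every $(d,d^{-c})$-lock with $d\ge d_0$ gives $P(\mM)=0$ for some $m$.
\end{proposition}

This completes the proof of the theorem. Indeed, suppose that (i) fails, and take a lock from Proposition~\ref{prop:lock} with $d\ge d_0$. The sender prepares one copy of the opening state for each $X_t$, using $\mN$ a total of $mj$ times. The receiver reads $s$, guesses $a$, and undoes the encryption.

The qubit $Y$ then undergoes a Pauli channel whose probability of no error is at least $0.96\cdot0.95>0.9$. Its coherent information is at least $1-h_2(0.1)-0.1\log3>1/3$, where $h_2$ is the binary entropy. Hence $Q(\mN\otimes\mM)>1/(3mj)$ although $P(\mM)=0$, so (vi) fails.

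\subsection{Proof of Proposition~\ref{prop:zero}}

We show that the environment can estimate every observable of the receiver without bias and with no larger second moment. This criterion comes from~\cite{ZW1,Hir}. In~\cite{ZW1} it holds in the presence of arbitrary ancillas and therefore tensorizes. Here it must fail with ancillas, since an ancilla can open the lock, so all block lengths have to be treated directly. Write $\varepsilon=d^{-c}$, $\kappa=d^2+1$, and $\Phi_0=\sum_a\Lambda_a$.

\emph{Kernels.} Let $\mathcal H$ be the input space of $\mM$. Let $\mathcal A$ be the algebra of output operators $O=(O_s)_{s\in[m]}$, with $O_s=\sum_vO_{s,v}\otimes\xi_v$ acting on $GY$. Give $\mathcal A$ any inner product.

A \emph{kernel} is a Hermitian operator $K$ on $\mathcal A\otimes\mathcal H$. We specify it through the operators $K(O)=\langle O|K|O\rangle$ on $\mathcal H$, for all $O\in\mathcal A$. Inequalities between kernels refer to the operator order on $\mathcal A\otimes\mathcal H$. Thus $K\ge0$ means that $K(O)=\sum_jk_j(O)^\dagger k_j(O)$ with each $k_j$ linear, and inequalities between positive kernels can be tensored.

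Given a \emph{Hermitian} $O\in\mathcal A^{\otimes n}$ and $\sigma\ge0$ on $\mathcal H^{\otimes n}$, write $\av K=\Tr[K(|O\rangle\langle O|\otimes\sigma)]$ for an $n$-fold kernel $K$.

Call a kernel \emph{classical} if $K(O)=\sum_z|\theta_z(O)|^2M_z$, where $M_z\ge0$ and the linear functionals $\theta_z$ are real on Hermitian operators. In that case
\begin{equation}\label{eq:cond}
\av{K\otimes K'}_{O,\sigma}=\sum_z\av{K'}_{O_z,\sigma_z},
\end{equation}
where $O_z=(\theta_z\otimes\id)(O)$ is Hermitian and $\sigma_z=\Tr_1[(M_z\otimes I)\sigma]\ge0$. So an inequality $\av{K'}\le\av{K''}$ that holds for all Hermitian $O$ and all $\sigma$ survives tensoring with a classical kernel.

\emph{Step 1: one channel use.} Let $\ntr$ be the normalized trace. Put $\bar o=\E_s\ntr O_s$ and $O^\circ_s=O_s-\bar oI$. Define the following operators on $X_s$, each linear in $O_s^\circ$:
\[
x_{s,0}=(1-\gamma)\Phi_0^\dagger(O^\circ_{s,0})+\gamma\ntr(O_s^\circ)I,\qquad x_{s,v}=\Phi_v^\dagger(O_{s,v})\quad(v\ne0).
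\]
With $\bar x_v=\E_sx_{s,v}$, we have
\[
\mM^\dagger(O)=\bar oI+\bar x_0+(1-2\gamma)\sum_{v\ne0}\bar x_v\otimes\xi_v .
\]
Define the positive kernels
\begin{gather*}
K_B(O)=\mM^\dagger(O^\dagger O),\qquad K_0(O)=\mM^\dagger(O)^\dagger\mM^\dagger(O),\qquad W(O)=\sum_{v\ne0}\bar x_v^\dagger\bar x_v,\\
V_0(O)=\E_s\ntr(O_s^{\circ\dagger}O^\circ_s)\,I,\qquad V_1(O)=\sum_{v\ne0}\E_s\Phi_0^\dagger(O_{s,v}^\dagger O_{s,v})_{X_s},\qquad V=V_0+V_1 .
\end{gather*}
Expanding in a Hermitian basis shows that $V_0$ is classical.

For any channel $\mM'$, the variance kernel $\mM'^\dagger(O^\dagger O)-\mM'^\dagger(O)^\dagger\mM'^\dagger(O)$ is positive by Stinespring's theorem, and it is concave in $\mM'$. For the second alternative in the definition of $\mM$ it is at least $V_1$. For the third it equals $V_0$. Hence
\begin{equation}\label{eq:KB}
K_0+\gamma V\le K_B .
\end{equation}

Next write $W=(1-\frac1m)W_\times+\frac1mW_=$, where
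\[
W_\times(O)=\sum_{v\ne0}\E_{s\ne s'}x_{s,v}^\dagger x_{s',v},\qquad W_=(O)=\sum_{v\ne0}\E_sx_{s,v}^\dagger x_{s,v}.
\]
Then
\begin{equation}\label{eq:WV}
W\le W_=\le V_1\le V\le\kappa V_0 .
\end{equation}
The first inequality is convexity. The second holds because $\Phi_v^\dagger(o)=J^\dagger(o\otimes u_v)J$ for an isometry $J$ and unitaries $u_v$ with $u_0=I$. The last follows from the kernel inequality $o^\dagger o\le d^2\ntr(o^\dagger o)I$ on $G$, which holds because $o\otimes\psi\mapsto o\psi$ has norm $\sqrt{\dim G}$ for the Hilbert--Schmidt inner product.

The environment holds $s$ and the systems $X_t$ with $t\ne s$. It also knows when the third alternative occurs, and then it holds $Y$. Let it measure each available $X_t$ with the POVM of~\eqref{eq:frame}, obtaining $z_t$, and compute
\[
\hat x_v=\frac1{m-1}\sum_{t\ne s}\Tr[x_{t,v}\Theta_{z_t}].
\]
As operators on the input, the first moment of $\hat x_v$ is $\bar x_v$, and its second moment is
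\begin{equation}\label{eq:second}
\frac{m-2}{m(m-1)^2}\sum_{t\ne t'}x_{t,v}^\dagger x_{t',v}+\frac1{m(m-1)}\sum_{t,z}|\Tr x_{t,v}\Theta_z|^2(F_z)_{X_t}\le\bar x_v^\dagger\bar x_v+\frac{c_3}mV_0 .
\end{equation}
This is a kernel inequality: add the terms $t=t'$ to the first sum and use $m(m-2)\le(m-1)^2$. The constant $c_3$ depends only on the lock.

In the third alternative, the environment also picks $v\ne0$ uniformly and measures $\xi_v$ on $Y$. Let $\hat\xi_v$ be $3/\gamma$ times the result if $\xi_v$ was measured, and zero otherwise. Its first moment is $\xi_v$, its second moment is $3/\gamma$, and $\hat\xi_v\hat\xi_{v'}=0$ for $v\ne v'$. The estimate of $O$ is
\[
\theta(O)=\bar o+\hat x_0+(1-2\gamma)\sum_{v\ne0}\hat x_v\hat\xi_v .
\]
Let $\{M_z\}$ be the whole measurement, viewed as a POVM on the input. Then $\sum_z\theta_z(O)M_z=\mM^\dagger(O)$, and $K_E(O)=\sum_z|\theta_z(O)|^2M_z$ is a classical kernel.

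For any operator $y$ linear in $O$,
\[
\sum_z(\theta_z-y)^\dagger M_z(\theta_z-y)=K_E-K_0+(\mM^\dagger(O)-y)^\dagger(\mM^\dagger(O)-y).
\]
The choice $y=\mM^\dagger(O)$ shows that $K_0\le K_E$. For an upper bound, choose $y=\bar oI+\bar x_0$, and use $(k+k')^\dagger(k+k')\le2k^\dagger k+2k'^\dagger k'$ together with~\eqref{eq:second}. We obtain
\begin{equation}\label{eq:KE}
K_0\le K_E\le K_0+(6/\gamma)W+\eta V,
\end{equation}
where $\eta\to0$ as $m\to\infty$ for a fixed lock.

\emph{Step 2: security over many uses.} Take $m$ even, with $m/2$ given by Lemma~\ref{lem:sample} for the system $X$ and $\delta=1$. We claim that, for all $n$,
\begin{equation}\label{eq:cross}
\av{W_\times^{\otimes n}}\le(2\varepsilon)^{n/2}\av{V^{\otimes n}} .
\end{equation}
Normalize $\sigma$ and fix a string $v=(v_1,\dots,v_n)$ with all $v_i\ne0$. Put $\Phi=\bigotimes_i\Phi_{v_i}$ and $\bar\Phi=\Phi_0^{\otimes n}$. For $s\in[m]^n$, the coefficient $O_{s,v}$ is a Hermitian operator on $G^n$. Let $x_s=\Phi^\dagger(O_{s,v})$ and $y_s=\bar\Phi^\dagger(O_{s,v}^2)$, both acting on the systems selected by $s$.

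Every state $\omega$ satisfies $-\bar\Phi(\omega_s)\le\Phi(\omega_s)\le\bar\Phi(\omega_s)$. The Cauchy--Schwarz inequality in an eigenbasis of $O_{s,v}$ therefore gives
\[
|\Tr\omega x_s|^2\le\|\Phi(\omega_s)\|_1\,\Tr\omega y_s .
\]
Split the $m$ systems of each use into two equal halves, uniformly and independently. Let $x,y$ be the averages of $x_s,y_s$ over those $s$ that select only from first halves. Define $x',y'$ likewise for second halves. Since $\|\Phi(\tau)\|_1\le\varepsilon^n$ on product states, Lemma~\ref{lem:sample} and Cauchy--Schwarz give
\[
|\Tr\omega x|^2\le(2\varepsilon)^n\Tr\omega y\quad\text{for every state }\omega .
\]
The operators $x$ and $x'$ act on disjoint systems. Measure $x'$ and apply the last bound to each conditional state. As in~\eqref{eq:WV} we have $x'^2\le y'$, so
\[
\Tr\sigma xx'\le(2\varepsilon)^{n/2}(\Tr\sigma x'^2)^{1/2}(\Tr\sigma y)^{1/2}\le(2\varepsilon)^{n/2}\,\frac{\Tr\sigma y+\Tr\sigma y'}2 .
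\]
Average over the splitting and sum over $v$. The left side becomes $\av{W_\times^{\otimes n}}$ and the last fraction becomes $\av{V_1^{\otimes n}}$. This proves~\eqref{eq:cross}.

For a partition $R,S,T$ of $[n]$, let $K_E^RW^SV^T$ be the tensor product with the indicated factor on each part. By~\eqref{eq:WV},
\[
0\le W\le(1-\tfrac1m)W_\times+\tfrac\kappa mV_0\quad\text{and}\quad0\le V\le\kappa V_0 .
\]
Insert these bounds on $S$ and $T$ respectively, and expand. In each term, every factor other than $W_\times$ is classical, so \eqref{eq:cond} and~\eqref{eq:cross} apply. Finally use $V_0\le V$. The result is
\[
\av{K_E^RW^SV^T}\le\big(\sqrt{2\varepsilon}+\kappa/m\big)^{|S|}\kappa^{|T|}\,\av{K_E^RV^{S\cup T}} .
\]
Put $b=c/5$. For large $d$, and then large $m$, we have $\sqrt{2\varepsilon}+\kappa/m\le\kappa^{-b}$. The inequality also holds with prefactor one, because $W\le V$. Taking the better of the two bounds gives, for every $r\in[1,\kappa]$,
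\begin{equation}\label{eq:mixed}
\av{K_E^RW^SV^T}\le r^{|T|-b|S|}\,\av{K_E^RV^{S\cup T}} .
\end{equation}

\emph{Step 3: removing the losses.} Fix $n$, $O$ and $\sigma$, and define
\[
\Pi(x,y)=\av{(K_0+xW+yV)^{\otimes n}}\qquad(x,y\ge0).
\]
This is a polynomial with nonnegative coefficients. Replace $K_0$ by the larger $K_E$, expand and apply~\eqref{eq:mixed}, and then use the upper bound in~\eqref{eq:KE}. This gives
\begin{equation}\label{eq:rec}
\Pi(x,y)\le\av{(K_E+(xr^{-b}+yr)V)^{\otimes n}}\le\Pi(6/\gamma,\;\eta+xr^{-b}+yr).
\end{equation}
Now fix the constants
\[
t=\frac b{2+2b},\qquad x=\Big(\frac{12}{\gamma^2}\Big)^{1/t},\qquad r=\Big(\frac{2(x+2)}\gamma\Big)^{2/b},\qquad y=r^{-1-b}.
\]
They depend only on $c$. Take $d_0$ large enough for Step~2 and for $\kappa\ge r$. Given the lock, take $m$ large enough for Step~2 and for $\eta\le y$. Then
\[
6/\gamma=\tfrac\gamma2x^t,\qquad\eta+xr^{-b}+yr\le(x+2)r^{-b}=\tfrac\gamma2y^t .
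\]
Since $\gamma/2\le(\gamma/2)^{1-t}$, inequality~\eqref{eq:rec} and H\"older's inequality yield
\[
\Pi(x,y)\le\Pi(\gamma/2,\gamma/2)^{1-t}\,\Pi(x,y)^t .
\]
Hence $\Pi(x,y)\le\Pi(\gamma/2,\gamma/2)$. Combining this with \eqref{eq:KE}, \eqref{eq:WV} and~\eqref{eq:KB}, we conclude that
\begin{equation}\label{eq:final}
\av{K_E^{\otimes n}}\le\Pi(x,y)\le\Pi(\gamma/2,\gamma/2)\le\av{(K_0+\gamma V)^{\otimes n}}\le\av{K_B^{\otimes n}}
\end{equation}
for every $n$, every Hermitian $O$, and every $\sigma$.

\emph{Step 4: no privacy.} Let $\rho_0,\rho_1$ be inputs to $\mM^{\otimes n}$. Let $p_0,p_1$ be the laws of the environment's outcomes, and let $\theta$ be its estimate of $O=\operatorname{sgn}\mM^{\otimes n}(\rho_0-\rho_1)$. By~\eqref{eq:final}, $\sum_zp_u(z)\theta_z^2\le1$ for $u=0,1$. Therefore
\[
\|\mM^{\otimes n}(\rho_0-\rho_1)\|_1^2=\Big(\sum_z\theta_z\,[p_0(z)-p_1(z)]\Big)^2\le2\|p_0-p_1\|_1\le2\,\|(\mM^c)^{\otimes n}(\rho_0-\rho_1)\|_1 .
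\]
If $P(\mM)>0$, private codes for one bit would make the left side tend to $4$ and the right side tend to $0$. Hence $P(\mM)=0$. \qed

\section{Proofs of the corollaries}

Let $\sigma>0$ have eigenvalues $\sigma_i$, and put $\ell(a,b)=(\ln a-\ln b)/(a-b)$. The negative second derivative of the entropy, in nats, in the direction $\Delta$ is
\[
g_\sigma(\Delta)=\sum_{i,j}|\Delta_{ij}|^2\ell(\sigma_i,\sigma_j)=\int_0^1\sup_O\big\{2\operatorname{Re}\Tr O^\dagger\Delta-\Tr\sigma[(1-t)O^\dagger O+tOO^\dagger]\big\}\,dt .
\]
We use the following case of the criterion of Zhu and Wang~\cite{ZW1}. Suppose that a POVM $\{M_z\}$ and linear functionals $\theta_z$, real on Hermitian operators, satisfy
\begin{equation}\label{eq:lift}
\sum_z\theta_z(O)M_z=\mN^\dagger(O),\qquad\sum_z|\theta_z(O)|^2M_z\le\mN^\dagger(O^\dagger O)\ \text{ as kernels}.
\end{equation}
Then $\mN$ is classically dominated. Indeed, replacing an operator $O$ on $BC$ by $((\theta_z\otimes\id)(O))_z$ preserves the linear term in the supremum and does not increase either quadratic term. So $H(BC)-H(ZC)$ is convex in $\rho_{AC}$, which is~\eqref{eq:dom}. If $\theta_z(I)=1$, the difference of the two kernels is unchanged when a multiple of $I$ is added to $O$.

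\begin{proof}[Proof of Corollary~\ref{cor:dep}]
Write $\xi_1,\xi_2,\xi_3$ for the traceless Pauli matrices. Take $M_{i,\pm}=(I\pm\xi_i)/6$, $\theta_{i,\pm}(I)=1$, and $\theta_{i,\pm}(\xi_j)=\pm3\lambda\delta_{ij}$. The first condition in~\eqref{eq:lift} holds. For $O=\sum_io_i\xi_i$, the difference of the two kernels is
\[
(1-\lambda-3\lambda^2)\sum_i|o_i|^2I+\lambda O^\dagger O .
\]
This is positive when $\lambda\le\lambda_*$.

Conversely, suppose that $\mu$ dominates the channel. Expanding~\eqref{eq:rel} to second order gives $g_{\sigma_{BC}}(\Delta_{BC})\le\int g_{\sigma^\psi}(\Delta^\psi)\,d\mu$ for traceless Hermitian $\Delta$. By homogeneity, $\sigma$ need not be normalized.

Let $k=\sum_i|i\rangle\otimes\xi_i$, which maps $A$ into $\mathbb C^3\otimes A$ and satisfies $k^\dagger k=3I$. For $C=\mathbb C^3\oplus\mathbb C$ and $\epsilon,t>0$, take
\[
\sigma=\begin{pmatrix}(3+\epsilon)I-kk^\dagger&0\\0&tI\end{pmatrix},\qquad\Delta=\begin{pmatrix}0&k\\k^\dagger&0\end{pmatrix}.
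\]
The channel maps $k$ to $\lambda k$ and $kk^\dagger$ to $\lambda kk^\dagger+(1-\lambda)I$. So the upper block of $\sigma_{BC}$ has eigenvalue $2+\epsilon-2\lambda$ on the range of $k$.

After the measurement, $k^\psi$ is the unit Bloch vector of $\psi$. It is an eigenvector of $(kk^\dagger)^\psi$ with eigenvalue one. Since $\mu$ has total mass two, the inequality reads
\[
12\lambda^2\,\ell(2+\epsilon-2\lambda,t)\le4\,\ell(2+\epsilon,t).
\]
Divide by $\ln(1/t)$, let $t\to0$, and then let $\epsilon\to0$. This gives $3\lambda^2\le1-\lambda$, that is, $\lambda\le\lambda_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ppt}]
Let $\mN_H$ be a PPT channel with $P>0$~\cite{HHHO,SY}. It is not entanglement breaking. Mix it with a small weight $w$ of the completely depolarizing channel. The result $\mN_0$ is still PPT and not entanglement breaking.

The same is true of the channel $\mN$ that applies $\mN_0$ with probability $p>0$ and otherwise outputs an erasure flag. For an output operator $O$ with diagonal blocks $o$ and $e$, where $e$ is the scalar on the flag, use the POVM of~\eqref{eq:frame} and
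\[
\theta_z(O)=e+p\Tr[\mN_0^\dagger(o-eI)\Theta_z].
\]
The first condition in~\eqref{eq:lift} holds, and for the second we may take $e=0$. The right side is then at least $pw\ntr(o^\dagger o)I$. The left side is at most a constant times $p^2\ntr(o^\dagger o)I$. So $\mN$ is classically dominated for small $p$.

For the second statement, $\mN_H$ is not classically dominated, by Theorem~\ref{th:main}. Hence some power $\mN_H^{\otimes j}$ opens a lock with $\varepsilon$ as small as we wish. Erase the whole output of $\mN_H^{\otimes j}$ with probability $1/2$. The resulting channel is PPT and antidegradable.

Use the opening state, with $U=a$ and $C=G$. Fano's inequality gives $H(U|BC)<3/2$. Given the outcome of any measurement of $A^j$, the key is $3\varepsilon$-close to uniform and independent of $G$. The Alicki--Fannes inequality then gives $H(U|ZC)>3/2$ for small $\varepsilon$. So~\eqref{eq:dom} fails for every measurement.
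\end{proof}

\section{Conclusions}

The capacity identities~\eqref{eq:inert} admit a reverse data-processing theorem. They hold exactly when a measurement is completely less noisy than the channel, and every other channel has positive quantum capacity with some partner of zero private capacity. For guessing probabilities the relevant ordering is degradability~\cite{Bus}, whereas here it is the entropic ordering, and the depolarizing channel shows that the two differ.

The partners constructed in the proof are very large, and the rates they guarantee are small. We have not determined the value of the potential capacities when they are positive, nor bounded the ancilla dimension needed in Definition~\ref{def:dom}. It also remains open whether~\eqref{eq:lift} is necessary for classical domination in general, as it is for the qubit depolarizing channel.

\end{document}
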